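\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\LL{\mathcal{L}}
\newcommand\PP{\mathcal{P}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\DD{\mathcal{D}}
\newcommand\UU{\mathcal{U}}
\newcommand\NN{\mathcal{N}}
\newcommand\cA{\mathcal{A}}
\newcommand\bn{\mathbf{n}}

\begin{document}

\title[Sign patterns in all short intervals]{Sign patterns of the Liouville and M\"obius functions in all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matom\"aki, Radziwi{\l}{\l} and Tao proved that every sign pattern of length three of the Liouville function has positive lower density. We show that each such pattern has frequency at least $1/16-o(1)$ in \emph{every} interval $(x,x+Y]$ with $x\exp(-c(\log\log x)^2)\le Y\le x$. We also show that all sixteen patterns of length four occur in every interval with $Y\ge x\exp(-(\log x)^c)$ and $x$ large. Analogous results hold for the M\"obius function. The main step is a two-point Chowla estimate on sparse sets, in whose proof the matrix Bernstein inequality replaces the usual count of closed walks.
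\end{abstract}

\maketitle

\section{Introduction}

Our aim is to find a prescribed sign pattern of the Liouville function $\lambda$, or of the M\"obius function $\mu$, inside a prescribed short interval.

\begin{definition}
For $f\in\{\lambda,\mu\}$ and a pattern $\epsilon=(\epsilon_0,\dots,\epsilon_{k-1})$, let $N_f(\epsilon;x,Y)$ be the number of integers $n\in(x,x+Y]$ with $f(n+i)=\epsilon_i$ for all $0\le i<k$.
\end{definition}

\begin{conjecture}[Chowla \cite{chowla}]
For each $\epsilon\in\{-1,+1\}^k$ one has $N_\lambda(\epsilon;x,x)=(2^{-k}+o(1))x$ as $x\to\infty$.
\end{conjecture}

Hildebrand \cite{hil} found infinitely many occurrences of each pattern of length three. His result was strengthened in \cite{mrt} as follows.

\begin{theorem}[Matom\"aki--Radziwi{\l}{\l}--Tao]
Every pattern of $\lambda$ of length at most three, and every pattern of $\mu$ of length at most two, has positive lower natural density.
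\end{theorem}

Building on Tao's logarithmic two-point theorem \cite{tao}, Tao and Ter\"av\"ainen \cite{tt} obtained positive lower density for the patterns of $\lambda$ of length four. They also found the logarithmic densities for $\lambda$ up to length three and for $\mu$ up to length four; see \cite{tt2} for a partial result on length five. These arguments average over many scales, and give no information about a given short interval.

The case $k=2$ of Chowla's conjecture was recently proved by OpenAI \cite{oai}. Lichtman \cite{licht} and Hughes \cite{hughes} then bounded the two-point correlations by $O(x/(\log x)^{1-\varepsilon})$. By subtraction, this settles $k=2$ for $Y\ge x/(\log x)^{1-\varepsilon}$, and a positive proportion for $k=3$ follows as at the end of Section \ref{weights}. These two papers also save any fixed power of $\log x$ once integers with atypical factorisation are removed, so their method may well reach $Y=x/(\log x)^B$ for each fixed $B$. Our first result goes beyond all of these ranges.

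\begin{theorem}[Liouville patterns of length three]\label{main}
Suppose that
$$x\exp\big(-10^{-10}(\log\log x)^2\big)\le Y\le x.$$
Then, as $x\to\infty$, we have $N_\lambda(\epsilon;x,Y)=(\frac14+o(1))Y$ for every $\epsilon\in\{-1,+1\}^2$, and
$$N_\lambda(\epsilon;x,Y)\ge\Big(\frac1{16}-o(1)\Big)Y\qquad\text{for every }\epsilon\in\{-1,+1\}^3.$$
\end{theorem}

At the price of a weaker count, we can take much shorter intervals and longer patterns.

\begin{theorem}[Liouville patterns of length four]\label{main4}
There are absolute constants $c,C>0$ such that, if $x$ is large and $x\exp(-(\log x)^c)\le Y\le x$, then
$$N_\lambda(\epsilon;x,Y)\ge c\,(Y/x)^C\,Y\qquad\text{for every }\epsilon\in\{-1,+1\}^4.$$
\end{theorem}

The case $Y=x$ contains the lower density theorem of \cite{tt}. We know of no earlier result that places all patterns of length four in every interval of some length $o(x)$.

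For the M\"obius function, a pattern of length four must contain a zero, because of the multiples of $4$. This is the only obstruction.

\begin{theorem}[M\"obius patterns]\label{mainmu}
Put $\rho=\prod_p(1-2/p^2)$.
\begin{itemize}
\item[(i)] In the range of Theorem \ref{main}, for $\epsilon\in\{-1,0,+1\}^2$, the ratio $N_\mu(\epsilon;x,Y)/Y$ tends to $\rho/4$, $(6/\pi^2-\rho)/2$ or $1-12/\pi^2+\rho$, according as $\epsilon$ has no, one or two zero entries.
\item[(ii)] Theorem \ref{main4} holds with $\mu$ in place of $\lambda$, for each of the $65$ patterns in $\{-1,0,+1\}^4$ that contain a zero.
\end{itemize}
\end{theorem}

\begin{remark}
The statement one would most like is $N_\lambda(\epsilon;x,Y)\sim2^{-k}Y$ for all $k$ and all $Y\ge x^\theta$. We do not prove this, even for $k=2$. Heuristically, the range in Theorem \ref{main} is the limit of our method. A typical integer has about $\log\log x$ prime factors, and we can exchange each of them for only $(\log x)^{O(1)}$ other primes. Theorem \ref{main4} goes further by favouring integers with many prime factors.
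\end{remark}

We now describe the proof and its debts. As in \cite{tao}, we compare $\lambda(n)\lambda(n+1)$ with $\lambda(n)\lambda(n+p)$. As in the work of Helfgott and Radziwi{\l}{\l} \cite{hr} and Pilatte \cite{pilatte}, the comparison rests on a centred divisibility graph. To stay at one scale we use steps $pq$ with a ``padding'' factor $q$, an idea taken from \cite{oai}. A long list of padding primes makes the degrees very large. This feature also appears in the determinant method of OpenAI and of L\"u, Wang and Wu \cite{lww}; see \cite[\S2.2]{licht}.

The new observation is that, when the degrees are large, the operator attached to one prime nearly annihilates every vector supported on a residue class modulo another prime. Matrix concentration then shows that a product of three independent pieces of the graph is negligible. Thus a fourth power of the graph can be estimated directly. The argument has enough room to survive when almost all edges are deleted, as they are in a short interval.

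For patterns of length four we also need correlations of odd order. As in \cite{tt}, these change sign under dilation by a prime. We exploit this inside a bounded configuration built with the Chinese remainder theorem, in the spirit of Heath-Brown's construction \cite{hb}. No result of \cite{oai,licht,hughes,lww} is used in the proofs.

\section{Weighted averages}\label{weights}

Throughout, $x$ tends to infinity, $\LL=\log x$ and $\alpha=10^{-3}$. Implied constants and $o(1)$ terms may depend on quantities called \emph{fixed}, and are uniform in everything else. The letters $p,\varpi$ denote primes, except that we sometimes explicitly allow $p=1$. We write $e(t)=e^{2\pi it}$, and $\E$ for an average or an expectation. Put
\begin{gather*}
y=\exp(\LL^\alpha),\qquad R_1=\exp(\LL^{3\alpha}),\qquad R_2=\exp(\LL^{4\alpha}),\\
P_0=\exp(\LL^{20\alpha}),\qquad P_1=\exp(\LL^{21\alpha}),\qquad A=\log\log\log x.
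\end{gather*}

By the Landau--Page theorem \cite[Ch.~14]{dav}, for a small absolute $c_1>0$, at most one primitive character $\chi_*$ of conductor $q_*\le R_2$ has an $L$-function with a zero in the region $\Re s>1-c_1/\log R_2$, $|\Im s|\le R_2$. The character and its zero $\beta$ are then real. Let $p_*$ be the largest prime factor of $q_*$. Since $q_*\to\infty$ and $q_*$ is squarefree up to a factor $4$, we have $p_*\to\infty$. If $\chi_*$ does not exist, all terms and conditions involving it are to be ignored. (By \cite{siegel} this is always the case for small $c_1$, but we do not need that result.)

We use three sets of primes:
\begin{gather*}
\QQ_0=\{\varpi\ne p_*:y<\varpi\le\exp(\LL^{2\alpha})\},\\
\PP=\{p:P_0<p\le P_1\},\qquad \QQ_1=\{\varpi:P_1<\varpi\le P_1^A\}.
\end{gather*}
Denote their reciprocal sums by $L_0$, $L$ and $L_1$. Then $L_0$ and $L$ are $\alpha\log\LL+O(1)$, and $L_1=\log A+o(1)$. Let $\omega_i(n)$ count the primes of $\QQ_i$ that divide $n$.

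As in \cite{mrt}, let $\bn$ be a Haar-random profinite integer, so that its residues to coprime moduli are independent and uniform. Brun's truncation lets us pass between $\bn$ and ordinary integers.

\begin{lemma}[Transference]\label{transfer}
Let $\psi_1,\dots,\psi_G$ be integer linear polynomials with leading coefficients in $[1,y]$, where $G\le\LL^{1/4}$, and let $M\le y$. Suppose that $|F|\le1$, and that $F(n)$ depends only on $n\bmod M$ and on which primes of $\QQ_0\cup\PP\cup\QQ_1$ divide which $\psi_i(n)$. If $n$ is uniform on at least $\lfloor\sqrt x\rfloor$ consecutive integers, then
$$\E F(n)=\E F(\bn)+O(\exp(-\LL^{1/2})).$$
\end{lemma}

\begin{proof}
Let $E$ be the set of residue classes, modulo the primes in question, on which some $\psi_i$ vanishes. Let $\xi(n)\subset E$ consist of the classes containing $n$. For each value of $n\bmod M$, regard $F$ as a function on subsets of $E$, equal to zero on subsets that never occur. M\"obius inversion gives $F(\xi)=\sum_{\zeta\subset\xi}\hat F(\zeta)$ with $|\hat F(\zeta)|\le2^{|\zeta|}$.

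Put $t=\lceil\LL^{1/2}\rceil$ and discard the terms with $|\zeta|\ge t$. This causes no error if $|\xi|<t$. Otherwise the error is at most
$$1+\sum_{j<t}2^j\binom{|\xi|}j\le3^t\binom{|\xi|}t.$$
The retained sum and this last majorant are linear combinations of indicators of residue classes. Their coefficients have total size at most $M3^t(|E|+1)^t=x^{o(1)}$. Hence their expectations for $n$ and for $\bn$ differ by at most $x^{-1/2+o(1)}$. Finally,
$\E\binom{|\xi(\bn)|}t\le(G\log\LL)^t/t!\le(3e)^{-t}$.
\end{proof}

Given $1\le\kappa\le\LL^{\alpha/4}$, let $\mathcal S$ be the set of products of at most $2\kappa L_0$ distinct primes of $\QQ_0$. Define
\begin{equation}\label{wdef}
w(n)=\frac1Z\sum_{s\in\mathcal S,\ s\mid n}(\kappa-1)^{\omega_0(s)},\qquad Z=\prod_{\varpi\in\QQ_0}\Big(1+\frac{\kappa-1}\varpi\Big).
\end{equation}
Thus $w=1$ if $\kappa=1$. In general $0\le w(n)\le\kappa^{\omega_0(n)}/Z$, with equality on the right if $\omega_0(n)\le2\kappa L_0$. Also
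\begin{equation}\label{wmax}
w(n)\le(1+\kappa\LL)^{2\kappa L_0}\le\exp(\kappa\log^2\LL)=y^{o(1)}\qquad(1\le n\le x^3).
\end{equation}
All our results will be deduced from the following estimate.

\begin{theorem}[Weighted two-point estimate]\label{two}
Fix integers $g\ge2$ and $h\ge1$, and put $c_g=10^{-9}/g$. Let $1\le\kappa\le\LL^{c_g}$ and
$$R=\exp(c_g\kappa\log^2\LL).$$
Let $I\subset[x,3x]$ be an interval of length $|I|\ge x/R$. Let $r\bmod M$ be any residue class with $M\le R$ and $p_*\nmid M$. Let $a_in+b_i$, $1\le i\le g$, be pairwise non-proportional integer forms with $1\le a_i\le R$ and $|b_i|\le R$, the first two being $n$ and $n+h$. Then
$$\E_{n\in I,\ n\equiv r\ (M)}\ \lambda(n)\lambda(n+h)\prod_{i=1}^gw(a_in+b_i)=o(1).$$
\end{theorem}

With these data, and for $p\in\PP\cup\{1\}$, write
\begin{gather*}
\cA_p=\{n\in pI:n\equiv pr\ (M)\},\qquad W_p(n)=\prod_{i=1}^gw(a_in+b_ip),\\
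C_p=\E_{n\in\cA_p}\lambda(n)\lambda(n+hp)W_p(n).
\end{gather*}
Here $pI$ is the dilate of the real interval $I$. The theorem asserts that $C_1=o(1)$.

Call a pair $(j_0,j_1)$ \emph{normal} if $\kappa L_0/2\le j_0\le2\kappa L_0$ and $1\le j_1\le2L_1$. Call an integer $n$ normal if $(\omega_0(n),\omega_1(n))$ is normal.

\begin{lemma}\label{mass}
We have $\E_{n\in\cA_p}W_p(n)=1+o(1)$. The $n$ for which some $a_in+b_ip$ is not normal contribute $o(1)$ to this average. Both claims hold for any modulus $M\le y$.
\end{lemma}

\begin{proof}
By \eqref{wmax} we may replace $W_p$ by $\min(W_p,y)$. By Lemma \ref{transfer} we may then replace $n$ by $\bn$. The condition modulo $M$ is now independent of the weight. The weight is at most
$$\widetilde W=Z^{-g}\prod_i\kappa^{\omega_0(a_i\bn+b_ip)},$$
with equality when all the values $a_i\bn+b_ip$ are normal.

Since $2R^2<y$, the $g$ forms have distinct roots modulo each $\varpi\in\QQ_0$. Therefore
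$$\E\widetilde W=Z^{-g}\prod_{\varpi\in\QQ_0}\Big(1+\frac{g(\kappa-1)}{\varpi}\Big)=1+o(1).$$
Under the probability measure with density proportional to $\widetilde W$, and for each $i$, the events $\varpi\mid a_i\bn+b_ip$ are independent. They have probability $\kappa/(\varpi+g(\kappa-1))$ for $\varpi\in\QQ_0$, and $1/\varpi$ for $\varpi\in\QQ_1$. By Chebyshev's inequality, $a_i\bn+b_ip$ is normal with probability $1-O(1/L_1)=1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainmu}(i)]
Take $\kappa=1$ and $g=2$ in Theorem \ref{two}. It shows that $\lambda(n)\lambda(n+h)$ has mean $o(1)$ on each fixed residue class in $(x,x+Y]$. The same holds for $\lambda(n)$, by the prime number theorem in progressions with the classical error term. So $(\lambda(n),\lambda(n+1))$ is equidistributed on each such class.

For length three we use an argument of Matom\"aki and of Sawin, recorded in \cite[\S7]{tt}. If $F(n)=\lambda(n)\lambda(n+1)\lambda(n+2)$, then
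$$|F(n)+F(n+1)|=1+\lambda(n)\lambda(n+3).$$
Hence the mean $\E F$ over $(x,x+Y]$ has modulus at most $\frac12+o(1)$. The frequency of $\epsilon$ is $\frac18(1+\epsilon_0\epsilon_1\epsilon_2\E F)+o(1)$, which is at least $\frac1{16}-o(1)$.

For $\mu$, fix a large $z$. Replace $\mu(n)$ by $\lambda(n)$ times the indicator that $\varpi^2\nmid n$ for all $\varpi\le z$. This changes $O(Y/z+\sqrt x)$ values, with an absolute implied constant. Apply equidistribution on each class modulo $\prod_{\varpi\le z}\varpi^2$, and let $z\to\infty$.
\end{proof}

\section{The length four case}

In this section we deduce Theorems \ref{main4} and \ref{mainmu}(ii) from Theorem \ref{two}. Correlations of odd order will be controlled by the following configuration.

\begin{lemma}\label{config}
Fix $\delta>0$, then a sufficiently large integer $s$, and then a sufficiently large $z$. Put $M_0=\prod_{\varpi\le z}\varpi^2$. If $x$ is large and $0<\eta\le1$, there are a positive integer $D\ll\eta^{-4}$ and integers $d_e,m_e$, indexed by $e=(e_0,\dots,e_4)\in\{1,\dots,s\}^5$, with the following properties.
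\begin{itemize}
\item[(i)] $D\le d_e\le(1+\eta)D$ and $|m_e|\le2\eta D$. Also $d_e\equiv1$ and $m_e\equiv0$ modulo $M_0$.
\item[(ii)] For $0\le i\le4$, the number $m_e+id_e$ does not depend on $e_i$.
\item[(iii)] The product $\prod_ed_e$ is squarefree and not divisible by $p_*$. The reciprocals of its prime factors sum to at most $\delta$.
\item[(iv)] $|\E_e\lambda(d_e)f_0(e)\cdots f_4(e)|\le\delta$ whenever $|f_i|\le1$ and $f_i$ does not depend on $e_i$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the theorem of \cite{mrttz} that, for fixed $k$ and $\theta>0$,
$$\int_X^{2X}\|\lambda\|_{U^k([t,t+H])}\,dt=o(X)\qquad(X^\theta\le H\le X,\ X\to\infty).$$
Let $D_1=C'\eta^{-4}$ with $C'$ fixed and large, and let $K=\lfloor D_1^{3/4}\rfloor$. Then $5M_0K\le\eta D_1$. We can choose $D\in[D_1,3D_1]$ with $D\equiv1\ (M_0)$ so that $\|\lambda\|_{U^5([D,D+5M_0K])}$ is as small as we wish, by taking $C'$ large.

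Choose $r_{i,j}$, for $0\le i\le4$ and $1\le j\le s$, independently and uniformly in $\{1,\dots,K\}$. Put
$$d_e=D+M_0\sum_ir_{i,e_i},\qquad m_e=-M_0\sum_ii\,r_{i,e_i}.$$
Then (i) and (ii) hold.

Five applications of Cauchy--Schwarz bound the $32$nd power of the left side of (iv) by the non-negative quantity $\E_{e,e'}\prod_{\omega\in\{0,1\}^5}\lambda(d_{e^\omega})$. Here $e^\omega_i$ is $e_i$ or $e_i'$ according to $\omega_i$. The pairs $e,e'$ that agree in some coordinate contribute at most $5/s$. For any other pair, fix the $r_{i,e_i'}$ and average over the $r_{i,e_i}$. Every factor other than $\lambda(d_e)$ omits one of these five variables. By Cauchy--Schwarz again, the average is $O_z(\|\lambda\|_{U^5([D,D+5M_0K])})$. Markov's inequality now gives (iv) with probability at least $3/4$.

Finally, no prime $\varpi\le z$ divides $d_e$. For $\varpi>z$ and $e\ne e'$ we have
$$\P(\varpi^j\mid d_e)\le\varpi^{-j}+K^{-1},\qquad\P(\varpi\mid d_e,\ \varpi\mid d_{e'})\le(\varpi^{-1}+K^{-1})^2.$$
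A common prime factor of $d_e$ and $d_{e'}$ is at most $5K$ unless $d_e=d_{e'}$, which has probability at most $1/K$. Summing over $\varpi$, we see that (iii) fails with probability $O_{s,\delta}(1/z+D_1^{-1/4}+1/p_*)$. This is less than $1/2$.
\end{proof}

Apply the lemma with a small absolute $\delta$, with $z\ge1/\delta$, and with $\eta=Y/(100x)$. Fix a class $b\bmod M_0$, and put $M=M_0\prod_ed_e$. By the Chinese remainder theorem, the integers $N$ satisfying
$$D(x+Y/3)<N\le D(x+2Y/3),\quad N\equiv b\ (M_0),\quad N\equiv-m_e\ (d_e)\text{ for all }e$$
form a progression $\NN$ with difference $M$. For each $e$, the integer $(N+m_e)/d_e$ is congruent to $b$ modulo $M_0$. It runs through a class modulo $M/d_e$ in a subinterval of $(x,x+Y-4]$ of length at least $Y/4$.

Let $V$ be the set of all the numbers $m_e+id_e$ with $0\le i\le4$, and let $g=|V|\le5s^5$. Take the least $\kappa\ge1$ for which $R\ge\max(M,10D,4x/Y)$. This maximum is $\ll(x/Y)^{O(1)}$, so $\kappa\le\LL^{c_g}$ if the constant $c$ in Theorem \ref{main4} is small. Choose $N\in\NN$ with probability proportional to $\prod_{v\in V}w(N+v)$. Choose $e$ uniformly and independently of $N$, and put
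$$n=(N+m_e)/d_e.$$

We claim that
\begin{equation}\label{corr}
\Big|\E\prod_{i\in J}\lambda(n+i)\Big|\le\delta+o(1)\qquad(J\subset\{0,\dots,4\},\ 1\le|J|\le3).
\end{equation}
If $|J|$ is odd, the product equals $\lambda(d_e)\prod_{i\in J}\lambda(N+m_e+id_e)$. We then apply (ii) and (iv) for each $N$.

If $J=\{i,i+h\}$, condition on $e$ and use $n'=n+i$ as the variable. The numbers $N+v=d_en'+(v-m_e-id_e)$ are pairwise non-proportional forms in $n'$, with coefficients of size at most $10D$. Two of them are $d_en'$ and $d_e(n'+h)$, and the factor $d_e<y$ does not affect $w$. So \eqref{corr} follows from Theorem \ref{two} and Lemma \ref{mass}.

Either $\kappa=1$ and $w=1$, or \eqref{wmax} gives $w\le R^{1/c_g}\ll(x/Y)^{O(1)}$. By Lemma \ref{mass}, each value of $n$ therefore has probability $\ll(x/Y)^{O(1)}/Y$. It is thus enough to show that a given pattern begins at $n$ or at $n+1$ with probability $\gg1$.

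For $\lambda$, put $F(n)=\lambda(n)\cdots\lambda(n+3)$. By \eqref{corr}, the probabilities that $\epsilon$ begins at $n$ and at $n+1$ add up to
$$\tfrac1{16}\big(2+\epsilon_0\epsilon_1\epsilon_2\epsilon_3\,\E(F(n)+F(n+1))\big)+O(\delta).$$
Here and below the constants in $O(\delta)$ are absolute. Since $|F(n)+F(n+1)|=1+\lambda(n)\lambda(n+4)$, this sum is at least $\frac1{16}-O(\delta)$. Theorem \ref{main4} follows.

For $\mu$, choose $b$ so that, for $0\le i\le3$, the number $b+i$ is divisible by the square of a prime $\varpi\le z$ exactly when $\epsilon_i=0$. This is possible: use $4$ for one zero, and $9,25,49$ as needed for the others. At most three of the $\epsilon_i$ are non-zero. By \eqref{corr}, $\lambda(n+i)$ matches all of these with probability at least $\frac18-O(\delta)$.

It remains to bound the probability that $\varpi^2\mid n+i$ for some $\varpi>z$. Condition on $e$. For $\varpi\le y^{1/4}$, the event is empty or is a subprogression. By (iii), its relative density is asymptotically at most $1/\varpi$ if $\varpi\mid M$, and $1/\varpi^2$ otherwise. By Lemma \ref{mass} and (iii), these primes contribute $O(\delta)$. The larger primes affect a proportion $O(y^{-1/4})$ of $\NN$, so they contribute $o(1)$ by \eqref{wmax}. This proves Theorem \ref{mainmu}(ii).

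\section{A question about a random graph}\label{graph}

The rest of the paper proves Theorem \ref{two}. We first split it into two propositions.

Put $k_0=\lfloor\LL^\alpha\rfloor$, $k_1=\lfloor\LL^{100\alpha}\rfloor$ and $H=\lfloor\exp(\LL^{130\alpha})\rfloor$. Let $\DD$ be the set of $q=q_0q_1$, where $q_i$ is a product of $k_i$ distinct primes of $\QQ_i$. Put $S=\sum_{q\in\DD}1/q$. Each $q\in\DD$ is at most $H^{o(1)}$, and hence so is $1/S$.

For an ordinary or profinite integer $m$, put $j_i=\omega_i(m)-k_i$. Define $w^*(m)=\kappa^{j_0}/Z$ if $(j_0,j_1)$ is normal, and $w^*(m)=0$ otherwise. Then $w^*\le\kappa^{2\kappa L_0}\le R$. If $t$ is coprime to $q\in\DD$, then $w^*(qt)$ equals $w(t)$ for normal $t$ and vanishes otherwise. The $n\in\cA_p$ for which some $a_in+b_ip$ shares a factor with $q$ form a proportion $O(\LL/y)$. So Lemma \ref{mass} and \eqref{wmax} give
\begin{equation}\label{pad}
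\E_{n\in\cA_p}\lambda(n)\lambda(n+hp)\prod_iw^*\big(q(a_in+b_ip)\big)=C_p+o(1)
\end{equation}
for all $p\in\PP\cup\{1\}$ and $q\in\DD$.

Let $X>0$, and let $N$ be an ordinary or profinite integer. For $p\in\PP$ we define a symmetric matrix $B_p$ indexed by $\{1,\dots,H\}$. If $v=u+hpq$ with $q\in\DD$, write $m=N+u$ and put
$$B_p(u,v)=B_p(v,u)=\frac{MX}{S|I|pq}\,1_{X\in pqI}\,1_{q\mid m}\,1_{m\equiv pqr\ (M)}\prod_{i=1}^gw^*(a_im+b_ipq).$$
All other entries are zero. Note that $B_p$ does not depend on the residues of $N$ modulo the primes of $\PP$.

For a function $F(X,N)$, write
$$\E^*F=\frac1H\int_x^{xH}\E_{1\le j\le\sqrt x}F(X,\lfloor X\rfloor+j)\,\frac{dX}X,\qquad
\mathbf E^*F=\frac1H\int_x^{xH}\E F(X,\bn)\,\frac{dX}X.$$

\begin{proposition}\label{decouple}
For every function $f:\mathbb N\to[-1,1]$,
$$\E^*\Big|\sum_{p\in\PP}\sum_{u,v}\Big(1_{p\mid N+u}-\frac1p\Big)B_p(u,v)f(N+u)f(N+v)\Big|\ll AL^{3/4}.$$
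\end{proposition}

\begin{proposition}\label{shifts}
We have $\sum_{p\in\PP}C_p/p=o(L)$.
\end{proposition}

We check that these imply Theorem \ref{two}. Unfolding the definitions gives
\begin{multline}\label{unfold}
\E^*\sum_{u<v}B_p(u,v)\lambda(N+u)\lambda(N+v)\\
=\sum_{q\in\DD}\frac1{Sq}\cdot\frac M{p|I|}\sum_{\substack{m:\ q\mid m\\m\equiv pqr\ (M)}}\theta_{p,q}(m)\lambda(m)\lambda(m+hpq)\prod_iw^*(a_im+b_ipq).
\end{multline}
Here $0\le\theta_{p,q}\le1$, and $\theta_{p,q}(m)=(1-hpq/H)1_{m\in pqI}$ unless $m$ is within $2\sqrt x$ of an endpoint of $pqI$. These exceptional $m$ contribute $O(R^{g+2}x^{-1/2}/p)=o(1/p)$.

Writing $m=qn$ and using \eqref{pad}, we find that \eqref{unfold} equals $C_p+o(1)$. If we insert the factor $1_{p\mid N+u}=1_{p\mid m}$ and write $m=pqn$, we obtain $(C_1+o(1))/p$ instead. Proposition \ref{decouple} therefore gives
$$\sum_{p\in\PP}\frac{C_1-C_p}p=O(AL^{3/4})+o(L)=o(L).$$
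Proposition \ref{shifts} now yields $C_1=o(1)$.

\section{Initial estimates}

To prove Proposition \ref{decouple} we need one weight on the vertices that is suitable for all the $B_p$ at once. Let $Q(m)$ be the product of the primes of $\QQ_0\cup\QQ_1$ dividing $m$, and let $\tau^*(m)$ count the divisors of $m$ in $\DD$. Put
$$T=3AL_1\log P_1,\qquad\sigma_r(m)=\frac M{\varphi(M/(r,M))}1_{(m,M)=(r,M)}.$$
Thus $T\le\LL^{22\alpha}$, and $\sigma_r$ has mean one. With $m=N+u$, define
$$\nu(u)=\frac{w^*(m)\tau^*(m)}S\,\big(\sigma_r(m)+\sigma_{r+h}(m)\big)\,\frac{1_{|\log(X/(xQ(m)))|\le T}}{2T}.$$
Crudely, $\nu(u)\le H$.

If $B_p(u,v)\ne0$, then $\nu(u)$ and $\nu(v)$ are positive. Indeed, at either endpoint we have $X/(xQ)=(X/(xpq))\cdot p/s$, where $s=Q/q$. The first factor lies in $[1,3]$, and normality gives $\log s\le2\kappa L_0\LL^{2\alpha}+2AL_1\log P_1\le T$. So we may define
$$\deg_p(u)=\frac1{\nu(u)}\sum_vB_p(u,v),$$
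with the value zero if $\nu(u)=0$. Put $\Delta=R^{3g}$ and $\gamma=R^{-100g}$. Note that $R$ exceeds every fixed power of $\LL$.

\begin{proposition}\label{degrees}
The following hold for every $p\in\PP$.
\begin{itemize}
\item[(i)] $\mathbf E^*\sum_u\nu(u)\le2$.
\item[(ii)] For all $X,N,u$ we have $\deg_p(u)\le\Delta$. If $p'\in\PP\setminus\{p\}$ and $b$ is an integer, then
$$\sum_{v\equiv b\ (p')}B_p(u,v)\le\gamma\Delta\,\nu(u).$$
\item[(iii)] $\mathbf E^*\sum_u\nu(u)\deg_p(u)^4\ll A^4$.
\end{itemize}
\end{proposition}

\begin{proof}
If $w^*(m)\ne0$, the range of $X$ allowed by $\nu$ lies inside $[x,xH]$. So the last factor of $\nu$ has integral one against $dX/X$. The left side of (i) is therefore
$$2\sum_{q\in\DD}\frac1{Sq}\,\E\big(w^*(\bn)\ \big|\ q\text{ divides }\bn\big).$$
Each conditional expectation is at most one, by the definition of $Z$. This gives (i).

In (ii) and (iii) we treat the neighbours $v>u$. The neighbours $v<u$ are treated identically: replace $r$ by $r+h$ and $b_i$ by $b_i-ha_i$, and exchange the first two forms. Put $\eta=|I|/x$ and $M_1=M/(r,M)$. The contribution of $v>u$ to $\deg_p(u)$ is at most
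\begin{equation}\label{degree}
\E_{q\in\DD,\ q\mid m}\ \frac{6T\varphi(M_1)}\eta\,1_{X\in pqI}\,1_{m\equiv pqr\ (M)}\prod_{i=2}^gw^*(a_im+b_ipq).
\end{equation}
Each term of this average is at most $6TR^{g+1}\le\Delta/2$. For normal $(j_0,j_1)$ we have $3j_0/k_0\le\LL^{-\alpha/2}$ and $j_0\ge\frac25\alpha\kappa\log\LL$. Hence
\begin{equation}\label{tiny}
(3j_0/k_0)^{j_0}\le\exp(-\tfrac15\alpha^2\kappa\log^2\LL)=R^{-200g}\le\gamma/4.
\end{equation}
Since $q_0<P_0$, for each $q_1$ at most one $q_0$ satisfies $u+hpq_0q_1\equiv b\ (p')$. So this congruence selects a proportion at most $\binom{k_0+j_0}{j_0}^{-1}\le\gamma$ of the terms in \eqref{degree}. This gives (ii).

For (iii), fix $u$ and weight the pair $(X,m)$, where $m=\bn+u$, by $\nu(u)\,dX/X$. The total mass is at most $2$. It therefore suffices to bound the fourth moment of \eqref{degree} conditionally on a normal value of $(j_0,j_1)$. Under this conditioning:
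\begin{itemize}
\item $Q=Q(m)$ has $k_i+j_i$ prime factors in $\QQ_i$, and its law is proportional to $1/\varphi(Q)$;
\item the pair consisting of $t=X/(xQ)$ and $\bar m=mQ^{-1}\bmod M$ is independent of $Q$;
\item given $Q,t,\bar m$, the residues of $m$ modulo the primes of $\QQ_0$ not dividing $Q$ are independent, and uniform on the non-zero classes.
\end{itemize}
Expand the fourth power using four independent uniform divisors $q^{(1)},\dots,q^{(4)}\in\DD$ of $Q$.

Suppose first that these four divisors are given and distinct. We claim that the product of the $4(g-1)$ factors $w^*$ has expectation $O(1)$ over the residues in the third item. For $i\ge2$ we have $0<|b_i|<y$. So a prime factor of $Q$ divides $a_im+b_ipq$ exactly when it divides $q$, and
$$w^*(a_im+b_ipq)\le Z^{-1}\prod_{\varpi\in\QQ_0,\ \varpi\nmid Q,\ \varpi\mid a_im+b_ipq}\kappa.$$
The roots of our $4(g-1)$ forms are distinct modulo $\varpi$, unless $\varpi$ divides some $a_{i'}b_iq^{(l)}-a_ib_{i'}q^{(l')}$ with $(i,l)\ne(i',l')$. These integers are non-zero. For $l=l'$ this is by hypothesis, and for $l\ne l'$ it is because some prime exceeding $y$ divides $q^{(l)}$ but not $q^{(l')}$. They have $O(\LL)$ prime factors in all, and each such prime contributes a factor $1+O(\kappa^{4g}/y)$ to the expectation. Every other prime contributes $1+4(g-1)(\kappa-1)/(\varpi-1)$, and the product of these factors is $O(Z^{4(g-1)})$. The claim follows.

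It remains to handle the indicators in \eqref{degree}. With $s=Q/q$ they read
\begin{equation}\label{conditions}
xts\in pI,\qquad\bar ms\equiv pr\ (M).
\end{equation}
Given $t$ and $\bar m$, these confine $s$ to an interval of the form $[\sigma,(1+\eta)\sigma]$ and to one class modulo $M_1$.

List the primes of $Q$ in each $\QQ_i$ in random order. Each $s^{(l)}=Q/q^{(l)}$ then corresponds to independent uniform subsets $J_i^{(l)}\subset\{1,\dots,k_i+j_i\}$ of size $j_i$, for $i=0,1$. At the cost of a factor $2$, we may take the listed primes to be independent, with laws proportional to $1/(\varpi-1)$ on $\QQ_i$. This is because such primes are distinct with probability $1-o(1)$. By the Brun--Titchmarsh inequality, one of these primes lies in a given interval $[\sigma,(1+\eta)\sigma]$ and a given class modulo $M_1$ with probability
\begin{equation}\label{bt}
\ll\frac\eta{\varphi(M_1)L_1\log P_1}\quad\text{for }\QQ_1,\qquad\ll\frac\eta{\varphi(M_1)}\quad\text{for }\QQ_0.
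\end{equation}
Here we used $M_1/\eta\le R^2=y^{o(1)}$. We now distinguish three cases.

(a) \emph{The four sets $J_1^{(l)}$ are disjoint.} Select one index from each set, and condition on the primes at all other indices. The four conditions \eqref{conditions} are now independent, and \eqref{bt} applies to each. The contribution is $\ll(T/(L_1\log P_1))^4\ll A^4$.

(b) \emph{Case (a) fails, but each $J_0^{(l)}$ has an element lying in none of the other three.} This has probability $O(L_1^2/k_1)$. Arguing as before with these four elements, we get a contribution $\ll L_1^2T^4/k_1\ll1$.

(c) \emph{Some $J_0^{(l)}$ lies in the union of the other three.} By \eqref{tiny}, this has probability at most $\gamma$. The contribution is trivially at most $\gamma\Delta^4\le1$.

In (a) and (b) the four divisors are distinct, so the use of the claim was legitimate. This gives (iii).
\end{proof}

\section{Conclusion of the graph argument}

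We now prove Proposition \ref{decouple}. Define symmetric matrices
$$\widetilde B_p(u,v)=\frac{B_p(u,v)}{\sqrt{\nu(u)\nu(v)}},\qquad U_p(u,v)=\Big(1_{p\mid N+u}-\frac1p\Big)\widetilde B_p(u,v),$$
where $0/0=0$. The matrix $U_p$ is symmetric because $B_p(u,v)\ne0$ forces $u\equiv v\ (p)$. Put $U=\sum_{p\in\PP}U_p$ and $\phi(u)=\sqrt{\nu(u)}f(N+u)$. We must bound $\E^*|\langle\phi,U\phi\rangle|$.

By the spectral theorem and H\"older's inequality,
$$\E^*|\langle\phi,U\phi\rangle|\le\big(\E^*\|\phi\|^2\big)^{3/4}\big(\E^*\langle\phi,U^4\phi\rangle\big)^{1/4}.$$
Lemma \ref{transfer} and Proposition \ref{degrees}(i) give $\E^*\|\phi\|^2\le\E^*\sum_u\nu(u)\ll1$. So it suffices to prove
\begin{equation}\label{fourth}
\E^*\sum_{p_1,\dots,p_4\in\PP}\langle\phi,U_{p_1}U_{p_2}U_{p_3}U_{p_4}\phi\rangle\ll A^4L^3.
\end{equation}

\emph{Terms with a repeated prime.} We take absolute values of all entries and use $|f|\le1$. What remains is a sum of $H^{O(1)}$ terms of size $H^{O(1)}$, each depending on $O(1)$ forms in the sense of Lemma \ref{transfer}. So we may replace $\E^*$ by $\mathbf E^*$, with an error $o(1)$.

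The residues of $\bn$ modulo the primes of $\PP$ are independent of each other, of $\nu$ and of all the $B_p$. Averaging over them gives a factor at most $\prod_{p\in\{p_1,\dots,p_4\}}2/p$. The sum of this factor over tuples with a repetition is $O(L^3)$. It is therefore enough to show that
\begin{equation}\label{paths}
\mathbf E^*\|K_{p_1}K_{p_2}K_{p_3}K_{p_4}1\|_1\ll A^4,
\end{equation}
where $K_pG(u)=\nu(u)^{-1}\sum_vB_p(u,v)G(v)$ and $\|\cdot\|_a$ is the norm of $L^a(\nu)$.

For $F,G\ge0$ and $0\le\theta\le1$, with the usual interpretation at the endpoints, two applications of H\"older's inequality give
\begin{align*}
\sum_{u,v}B_p(u,v)F(u)G(v)&\le\|\deg_p\cdot F^{1/\theta}\|_1^\theta\,\|\deg_p\cdot G^{1/(1-\theta)}\|_1^{1-\theta}\\
&\le\|\deg_p\|_4\,\|F\|_{4/(3\theta)}\|G\|_{4/(3-3\theta)}.
\end{align*}
By duality, $K_p$ maps $L^a(\nu)$ to $L^b(\nu)$ with norm at most $\|\deg_p\|_4$ whenever $1/b=1/a+1/4\le1$. Going from $L^\infty$ to $L^1$ in four steps, we bound the norm in \eqref{paths} by $\prod_i\|\deg_{p_i}\|_4\le\sum_i\|\deg_{p_i}\|_4^4$. Now \eqref{paths} follows from Proposition \ref{degrees}(iii).

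\emph{Terms with four distinct primes.} Colour the primes of $\PP$ independently and uniformly with four colours. Let $U^{(i)}$ be the sum of the $U_p$ of colour $i$, and put
$$\Gamma=U^{(1)}U^{(2)}U^{(3)}U^{(4)}.$$
The sum of $U_{p_1}\cdots U_{p_4}$ over distinct primes is $4^4$ times the average of $\Gamma$ over colourings.

We shall use Schur's test in the following form. If $\sum_v|B(u,v)|\le\rho_1\nu(u)$ and $\sum_u|B(u,v)|\le\rho_2\nu(v)$, then the matrix $B(u,v)/\sqrt{\nu(u)\nu(v)}$ has operator norm at most $\sqrt{\rho_1\rho_2}$. In particular $\|\widetilde B_p\|\le\Delta$, and so $\|\Gamma\|\le(P_1\Delta)^4\le H$. Also $\|\phi\|^2\le H^2$. The next lemma therefore shows that the terms with distinct primes contribute $O(1)$ to \eqref{fourth}, which completes the proof of Proposition \ref{decouple}.

\begin{lemma}
Let $X$ and the colouring be given, and let $N$ be uniform on $\lfloor\sqrt x\rfloor$ consecutive integers. Then $\P(\|\Gamma\|>1)\ll H^{-19}$.
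\end{lemma}

\begin{proof}
We use the matrix Bernstein inequality \cite[Theorem 1.6]{tropp}. Let $Z_p$ be independent real $H\times H$ matrices of mean zero with $\|Z_p\|\le\rho$. Suppose that $\sum_p\E Z_pZ_p^{\mathsf T}$ and $\sum_p\E Z_p^{\mathsf T}Z_p$ have norm at most $\sigma^2$. Then
$$\P\Big(\Big\|\sum_pZ_p\Big\|\ge t\Big)\le2H\exp\Big(-\frac{t^2/2}{\sigma^2+\rho t/3}\Big).$$

First take $N=\bn$. Condition on its residues modulo $M$ and modulo all primes of $\QQ_0\cup\PP\cup\QQ_1$ except those of colour $2$. Outside an event of probability at most $HL^{\lceil\LL\rceil}/\lceil\LL\rceil!\le e^{-\LL}$, each $\bn+u$ has at most $\LL$ prime factors of colours $1,3,4$. Assume this, and put $\Omega=2\LL\Delta\le R^{4g}$. Schur's test gives $\|U^{(i)}\|\le\Omega$ for $i=1,3,4$.

Let $p$ have colour $2$, and let $\Pi_p$ be the coordinate projection onto $\{u:p\mid\bn+u\}$. It commutes with $\widetilde B_p$, and its mean is $1/p$ times the identity. Whatever the value of $\bn\bmod p$, Proposition \ref{degrees}(ii) and Schur's test give the key bounds
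$$\|U^{(1)}\Pi_p\|\le\sqrt\gamma\,\Omega,\qquad\|\Pi_pU^{(3)}\|\le\sqrt\gamma\,\Omega.$$
Put $Z_p'=U^{(1)}\Pi_p\widetilde B_p\Pi_pU^{(3)}$ and $Z_p=Z_p'-\E Z_p'$. The $Z_p$ are independent, their sum is $U^{(1)}U^{(2)}U^{(3)}$, and $\|Z_p\|\le2\gamma\Omega^2\Delta\le\gamma\Omega^3$. In the positive semidefinite order,
$$\E Z_pZ_p^{\mathsf T}\preceq\E Z_p'Z_p'^{\,\mathsf T}\preceq\gamma\Omega^2\,U^{(1)}\widetilde B_p(\E\Pi_p)\widetilde B_pU^{(1)}\preceq\frac{\gamma\Omega^4\Delta^2}p\,\mathrm{Id}.$$
The same bound holds for $\E Z_p^{\mathsf T}Z_p$, so we may take $\sigma^2=\gamma\Omega^6$.

Apply the inequality with $t=1/(e\Omega)$, noting that $\gamma\Omega^8\le R^{-68g}\le\LL^{-2}$. Undoing the conditioning, we obtain $\|\Gamma\|\le1/e$ with probability at least $1-2e^{-\LL}$. With $\ell=\lceil10\log H\rceil$, it follows that
\begin{equation}\label{trace}
\E\operatorname{tr}(\Gamma\Gamma^{\mathsf T})^\ell\le He^{-2\ell}+2e^{-\LL}H^{2\ell+1}\ll H^{-19}.
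\end{equation}

The trace is a sum of at most $(HP_1)^{8\ell}$ products of $8\ell$ entries of the matrices $U_p$. Each product has size at most $\Delta^{8\ell}$. It depends on at most $8g\ell\le\LL^{1/4}$ forms, in the sense of Lemma \ref{transfer}. Replacing $\bn$ by the ordinary random integer $N$ therefore changes the expectation by at most $\exp(O(\LL^{260\alpha})-\LL^{1/2})\ll H^{-19}$. So \eqref{trace} holds for $N$ too, and Markov's inequality finishes the proof.
\end{proof}

\section{An average over prime shifts}

It remains to prove Proposition \ref{shifts}. Expand each factor of $W_p$ by \eqref{wdef}, with divisors $s_1,\dots,s_g$. Only pairwise coprime $s_i$ contribute. For these, the conditions $n\equiv pr\ (M)$ and $s_i\mid a_in+b_ip$ combine into one condition $n\equiv pr'\ (M')$. Here $M'=Ms_1\cdots s_g\le R_1$, $p_*\nmid M'$, and $r'$ does not depend on $p$.

Thus, up to $o(1)$, $C_p$ is a combination of unweighted averages over such progressions. The coefficients $\prod_i(\kappa-1)^{\omega_0(s_i)}/(Zs_i)$ are non-negative and have sum at most one. We may therefore assume that $W_p=1$, with $M\le R_1$ and $p_*\nmid M$.

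Fix a large integer $z$. Splitting $r$ into classes modulo $M\prod_{\varpi\le z}\varpi$, we may further assume that every prime up to $z$ divides $M$. Now $M\ll R_1$, and still $p_*\nmid M$. We shall prove the bound $O_h(L/z)+o(L)$, which suffices on letting $z\to\infty$.

Partition $(P_0,P_1]$ into intervals $(P,(1+\eta')P]$, where $\eta'\asymp R_1^{-2}$. For each such interval and each reduced class $b\bmod M$, put
$$\UU=\{t\in(P,(1+\eta')P]:t\equiv b\ (M)\},\qquad\NN=\{n\in PI:n\equiv br\ (M)\}.$$
For $p\in\UU$, the sets $\cA_p$ and $\NN$ differ in $o(|\NN|)$ elements. Using the Brun--Titchmarsh inequality for the error terms, we get
\begin{equation}\label{cell}
\sum_{p\in\UU}\frac{C_p}p=\frac{\eta'}{\varphi(M)\log P}\Big(\E_{n\in\NN}\E_{t\in\UU}\frac{\varphi(M)}M\Lambda(t)\lambda(n)\lambda(n+ht)+o(1)\Big).
\end{equation}
The factors in front of the bracket sum to $O(L)$.

The explicit formula truncated at height $R_2$ \cite[Chs.~19--20]{dav} gives
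\begin{equation}\label{pnt}
\sum_{n\le t,\ n\equiv a\ (q)}\Lambda(n)=\frac1{\varphi(q)}\Big(t-1_{q_*\mid q}\,\chi_*(a)\frac{t^\beta}\beta\Big)+O(tR_2^{-1/2})
\end{equation}
for $q\le R_2$, $(a,q)=1$ and $P_0\le t\le x^3$. We use it first to remove $\Lambda$ from \eqref{cell}.

\begin{lemma}\label{fourier}
Uniformly for real $\theta$,
$$\Big|\E_{t\in\UU}\Big(\frac{\varphi(M)}M\Lambda(t)-1\Big)e(\theta t)\Big|\le\frac1z+o(1).$$
\end{lemma}

\begin{proof}
We may assume that $\E_{t\in\UU}\Lambda(t)e(\theta t)$ or $\E_{t\in\UU}e(\theta t)$ has modulus at least $1/R_1$. Note that $|\UU|\gg PR_1^{-3}$.

In the first case, detecting the class modulo $M$ by additive characters gives
$$\Big|\sum_{t\le P'}\Lambda(t)e((\theta+j/M)t)\Big|\gg PR_1^{-4}$$
for some integer $j$ and some $P'\in[P,2P]$. Choose a reduced fraction $a/q$ with $q\le P/R_1^9$ and $|\theta+j/M-a/q|\le R_1^9/(qP)$. Vinogradov's bound $\ll(Pq^{-1/2}+P^{4/5}+(Pq)^{1/2})\log^4P$ for the sum \cite[Ch.~25]{dav} forces $q\le R_1^9$. In the second case, sum the geometric series. In both cases, after renaming $a$ and $q$,
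$$\theta=a/q+O(R_1^9/P),\qquad M\mid q,\qquad q\le R_1^{11},$$
where $a/q$ need not be reduced.

Let $q'$ be the product of the primes dividing $q$ but not $M$. All of these exceed $z$. By \eqref{pnt} and partial summation, we may replace $\frac{\varphi(M)}M\Lambda(t)-1$, with an error $o(1)$, by
$$\Big(\frac{q'}{\varphi(q')}1_{(t,q')=1}-1\Big)-1_{q_*\mid q}\,t^{\beta-1}\Big(\frac{q'}{\varphi(q')}1_{(t,q')=1}\chi_*(t)\Big).$$
Write $t=b+Mj$. The factors $t^{\beta-1}$ and $e((\theta-a/q)t)$ vary by $o(1)$ over $q$ consecutive values of $j$. So it suffices to bound the Fourier coefficients of the two brackets, as functions of $j\bmod q$.

Those of the first bracket are zero or have modulus $1/\varphi(d)\le1/z$, where $1<d\mid q'$. The second bracket occurs only if $p_*\mid q'$. It is a product of local factors of mean modulus at most one. The factor at $p_*$ is $p_*/(p_*-1)$ times a Legendre symbol. By the evaluation of Gauss sums, the coefficients are $O(p_*^{-1/2})=o(1)$.
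\end{proof}

We have $|\NN+h\UU|\ll_h|\NN|$. By Lemma \ref{fourier} and Parseval's identity, replacing $\frac{\varphi(M)}M\Lambda(t)$ by $1$ changes the average in \eqref{cell} by $O_h(1/z)+o(1)$. Put
$$K=\lfloor\sqrt{P_0}\rfloor,\qquad F(m)=|\E_{1\le j\le K}\lambda(m+jhM)|.$$
Since $K=o(|\UU|)$, the resulting average has modulus at most
$$\E_{n\in\NN}\E_{t\in\UU}F(n+ht)+o(1)=\E_{m\in PI,\ m\equiv b(r+h)\ (M)}F(m)+o(1).$$

Now average over $b$, and over the $\asymp1/\eta'$ values of $P$ in a dyadic range $[P',2P']$. A last incomplete range contributes $o(1)$ to the total. A given $m$ lies in $PI$ for $O(|I|/(x\eta'))$ values of $P$. Also $b(r+h)$ is uniform on the classes $m\bmod M$ with $(m,M)=(r+h,M)$. So the average is at most a constant times the mean of $F(m)$ over
$$xP'\le m\le6xP',\qquad(m,M)=(r+h,M).$$
Split this set according to $d=(m,hM)$, and divide through by $d$. It remains to show that
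\begin{equation}\label{short}
\E_{X<m\le2X,\ (m,q)=1}\big|\E_{1\le j\le K}\lambda(m+jq)\big|=o(1)
\end{equation}
for $x\le X\le x^2$, $q\le R_1^2$ and $p_*\nmid q$.

For this we use the extension of the Matom\"aki--Radziwi{\l}{\l} theorem \cite{mr} to progressions, due to Klurman, Mangerel and Ter\"av\"ainen \cite[Theorem 1.5 and Corollary 1.6]{kmt}. We need the following case. Suppose that $K\ge10$, $Kq\le X$, $(\log K)^{-1/200}\le\varepsilon\le1$ and $q\le X^{\varepsilon^{200}}$. Suppose also that $q$ has at most $\pi(t)/100$ prime factors up to $t$, for each $t\ge K^{\varepsilon^2}$. Then there is a character $\chi\bmod q$ such that
\begin{multline*}
\int_X^{2X}\sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\sum_{\substack{t<n\le t+Kq\\n\equiv a\ (q)}}\lambda(n)-\frac{\chi(a)}{\varphi(q)}\frac{Kq}{3X}\sum_{n\le3X}\lambda(n)\overline\chi(n)\Big|^2dt\\
\ll\varepsilon\varphi(q)XK^2,
\end{multline*}
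with an absolute implied constant. In our situation these hypotheses hold for every fixed $\varepsilon>0$, once $x$ is large.

Since $q_*\nmid q$, partial summation from \eqref{pnt} gives
$$\Re\sum_{P_0<p\le x}\frac{\chi(p)p^{it}}p\ge-O(1)\qquad(|t|\le\LL).$$
By Hal\'asz's theorem \cite[Ch.~III.4]{ten}, the mean of $\lambda\overline\chi$ up to $3X$ is then $O(\LL^{-1/4})$, which is $o(\varphi(q)/q)$. The subtracted term above is therefore $o(K)$. Now \eqref{short} follows by Cauchy--Schwarz, on letting $\varepsilon\to0$.

This proves Proposition \ref{shifts}. Theorem \ref{two} follows, and with it Theorems \ref{main}, \ref{main4} and \ref{mainmu}.

\end{document}
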